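\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
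\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fn}{\mathfrak n}
\newcommand{\II}{\mathrm{II}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\Ext}{\operatorname{Ext}}

\title[Blow-up with surface tension]{Blow-up for the free boundary Euler equations with large surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a three-dimensional drop of ideal fluid can become singular in finite time however large its surface tension is. There are a time $T$ and a compact set of smooth velocity fields on the unit ball such that, for every coefficient of surface tension $\kappa\geq1$, one of these fields generates a solution whose vorticity blows up at time $T$ at a single interior point. The free boundary stays smooth and nearly spherical up to that time. Consequently, for fixed $\kappa>0$, there are perturbations of the drop at rest which have size $\ve$ in every $C^m$ norm and blow up at time $T/\ve$.
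\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A drop of incompressible inviscid fluid that moves under the action of surface tension alone is described in Lagrangian coordinates by
\begin{equation}\label{fb}
\begin{cases}
\ddot\eta=-\nabla p\circ\eta & \text{in }\Om,\\
\dive u=0 & \text{in }\Om(t),\\
p=\kappa\cA & \text{on }\Ga(t),\\
\eta(0)=\id,\quad\dot\eta(0)=u_0.
\end{cases}
\end{equation}
The initial shape $\Om$ will always be the unit ball of $\RR^3$. The embedding $\eta(t)$ preserves volume, its image is $\Om(t)$, and $\Ga(t)=\partial\Om(t)$. The velocity is $u=\dot\eta\circ\eta^{-1}$ and the pressure is $p$. The mean curvature $\cA$ of $\Ga(t)$ is normalized to equal $2$ on the unit sphere, and $\kappa>0$ is the coefficient of surface tension.

Disconzi and Ebin \cite{DE} studied the limit $\kappa\to\infty$. For data that converge suitably to a field tangent to $\partial\Om$, they showed that the solutions exist on a short time interval independent of $\kappa$, and converge there to an Euler flow in the fixed ball. This leaves the question of whether a sufficiently large surface tension keeps the motion smooth for all time. After a change of time scale, it is the question of whether small smooth perturbations of a drop at rest have global solutions. The answer is no.

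\medskip
\noindent\textbf{Theorem (Main result, stated precisely in theorem \ref{main}).}
{\it For every $\kappa>0$, there are initial velocities arbitrarily close to zero in $C^\infty$ for which the solution of \eqref{fb} blows up in finite time. The singularity is an interior point at which the vorticity is unbounded. The free boundary remains smooth.}
\medskip

In Eulerian coordinates the first equation reads $\partial_tu+u\cdot\nabla u=-\nabla p$, the boundary moves with the fluid, and the vorticity $\om=\curl u$ satisfies
\begin{equation}\label{vort}
\partial_t\om+\curl(\om\times u)=0 .
\end{equation}
We say that $\Ga$ is the \emph{radial graph} of $\rho:\partial\Om\to\RR$ if $\Ga=\{(1+\rho(y))y: y\in\partial\Om\}$. We write $B_r(x)$ for a ball, and $B_r=B_r(0)$.

\begin{theorem}\label{main}
There exist $T>0$, constants $C_m$, and a compact set $\cK\subset C^\infty(\overline\Om,\RR^3)$ of divergence free vector fields tangent to $\partial\Om$, with the following property. For every $\kappa\geq1$ there is a $u_{0\kappa}\in\cK$ whose solution to \eqref{fb} is smooth on $[0,T)$ and satisfies:

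1) There is a particle trajectory $x(t)$, converging as $t\to T$ to a point $x_*\in B_{1/4}$, such that
\[
\limsup_{t\to T}|\om(t,x(t))|=\infty .
\]
In particular, the maximal interval of existence is $[0,T)$.

2) $\Ga(t)$ is the radial graph of a function $\rho(t)$ which converges in $C^\infty$ as $t\to T$, and
\[
\|\rho(t)\|_{H^1}\leq \frac{C_0}{\kappa},\qquad \|\rho(t)\|_{C^m}\leq\frac{C_m}{\sqrt\kappa}\quad\text{for all }m .
\]

3) The vorticity is supported in $B_{1/4}$ and $\|u(t)\|_{W^{1,4}(\Om(t))}\leq C_0$. For every $r>0$, all spatial derivatives of $u$ remain bounded outside $B_r(x_*)$.
\end{theorem}

\begin{corollary}\label{small}
Let $\kappa>0$ and $0<\ve\leq\sqrt\kappa$. There is a $u_0\in\ve\cK$ for which the smooth solution of \eqref{fb} has lifespan exactly $T/\ve$. Its vorticity is unbounded, while its boundary stays smooth and within $C_0\ve^2/\kappa$ of the sphere in $H^1$.
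\end{corollary}

\begin{corollary}\label{limit}
Along a sequence $\kappa\to\infty$, the velocities in theorem \ref{main} converge, locally uniformly in $[0,T)\times\Om$, to a smooth solution of the Euler equations in the fixed ball whose lifespan is also $T$.
\end{corollary}

\begin{remark}
The data are tangent to a boundary of constant mean curvature, so they are of the kind considered in \cite{DE}. For such data the result of \cite{DE}, rescaled, gives a lifespan of order at least $1/\ve$. Corollary \ref{small} shows that this order cannot be improved, even for $C^\infty$ data.
\end{remark}

\begin{remark}
The datum $u_{0\kappa}$ depends on $\kappa$, although $T$ and $\cK$ do not. We make no claim that the singularity is stable. Vorticity is essential here, and we say nothing about irrotational drops, for which see \cite{Shao}.
\end{remark}

Local well-posedness of \eqref{fb} was proved by Coutand and Shkoller \cite{CS1}; see also \cite{SZ1,SZ2,DE}. The singularities of free boundary Euler flows known to us come from a degeneration of the boundary, which may touch itself \cite{CCFGG,CS2} or enclose a collapsing cavity \cite{LY1,LY2}. Such motions are far from a drop at rest. The continuation criteria in \cite{HLY,JL} leave room for a blow-up of the velocity gradient beneath a regular boundary, and theorem \ref{main} shows that this case occurs. In two dimensions, derivatives of the vorticity can grow exponentially or faster for as long as the solution exists \cite{HuLY,Hu}.

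In the absence of a free boundary, blow-up was obtained by Elgindi \cite{El} for $C^{1,\alpha}$ data, and by Chen and Hou \cite{CH} for smooth data in a cylinder. The cascade method of C\'ordoba and Mart\'inez-Zoroa \cite{CMZ,CMZZ} led in 2026 to blow-up from smooth data in $\RR^3$, by OpenAI \cite{OA} (see also \cite{Zh}); on the torus, by Alp\"oge, Buckmaster and Coiculescu \cite{ABC}; and in the axisymmetric class, by Shao, Wei and Zhang \cite{SWZ} (see also \cite{Cyl}). These are the works closest to ours. They do not imply theorem \ref{main}, because their solutions are not known to be stable. In a drop, the vorticity sets off capillary waves at once, and the waves act back on it. However weak this reaction is, it is far larger than the initial size of the small scales that produce the singularity.

We use no theorem from these recent papers, but we use their ideas. The following are due to \cite{OA}: the amplification of a plane wave \cite{CC} by the shear of the preceding one, with the reduced amplitude equation of section \ref{waves}; a wave profile whose slope is small on one side; and the removal of errors by a coercive two-point problem in time, with a boundary term that localizes the initial correction. Switching each wave on by a time cutoff, truncating in frequency, and letting the order of accuracy grow slowly are devices that appear in \cite{ABC}. Exact Lagrangian solutions with mixed endpoint conditions appear in \cite{SWZ}. Our boundary energy is modeled on that of Shatah and Zeng \cite{SZ1}.

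Three ingredients are new. The first is an estimate for the free boundary, uniform in $\kappa$, that requires only an $L^4$ bound on the interior vorticity and so survives the blow-up. The second is a cascade which works in the presence of an arbitrary small exterior field, merely Lipschitz in time, and depends continuously on that field. The third is a topological fixed point argument that couples the two and takes the place of a stability theorem.

\begin{notation}
The letter $C$ stands for constants independent of $\kappa$. The $H^s$ norm on $\Ga(t)$, defined by radial projection to $\partial\Om$, is $|\cdot|_s$, and $(\cdot,\cdot)$ is the inner product of $L^2(\Ga(t))$. The outer normal is $N$, the second fundamental form is $\II$, and $D_t=\partial_t+u\cdot\nabla$. On $\Om(t)$ we write $u=Pu+Qu$, where $Pu$ is divergence free and tangent to the boundary and $Qu$ is a gradient. On $\RR^3$, $\PP$ is the Leray projection and $K=\curl(-\Delta)^{-1}$ is the Biot--Savart operator. We abbreviate $C^l([0,T],H^m(\RR^3))$ to $C^lH^m$, and similarly for other spaces. Finally, $(v\otimes\xi)z=(\xi\cdot z)v$.
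\end{notation}

\subsection{Organization of the paper}
Section \ref{aux} lists the known results that we need. Section \ref{boundary} contains the estimates for the free boundary. In section \ref{system} we replace the boundary by a prescribed exterior field, state the blow-up result for the new system (theorem \ref{core}), and show how to correct its approximate solutions. Section \ref{waves} concerns the ordinary differential equations for one wave, and section \ref{successive} carries out the cascade. In section \ref{proof} we return to the drop.

\subsection{Scaling by time}\label{scaling}
If $(u,p,\Om(t))$ solves \eqref{fb} with coefficient $\kappa'$, then $(\ve u(\ve t),\ve^2p(\ve t),\Om(\ve t))$ solves it with coefficient $\ve^2\kappa'$. Small data and large surface tension are therefore the same regime. Corollary \ref{small} is theorem \ref{main} applied with $\kappa'=\kappa/\ve^2$.

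\subsection{A geometric interpretation of theorem \ref{main}}
Euler flows in a fixed domain are geodesics in the group of volume preserving diffeomorphisms, and they minimize the action as long as its second variation is positive \cite{Br}. Such a geodesic can be steered by prescribing its endpoint, at a polynomial cost, even when the initial value problem amplifies errors exponentially. The cascade produces geodesics whose endpoints acquire finer and finer structure while their initial velocities stay in a compact set. This cannot be done for the drop directly, since capillary waves have arbitrarily short periods and destroy the positivity. We therefore treat the interior as a two-point problem and the boundary as an initial value problem.

\section{Auxiliary results}\label{aux}

We use the local theory in the following form \cite{CS1,SZ2,DE,JL}.

\begin{proposition}\label{lwp}
Let $\kappa>0$. A smooth bounded domain and a divergence free field that is smooth on its closure determine a unique smooth solution of the free boundary Euler equations on some time interval. The volume, the momentum and the energy $\frac12\|u\|_{L^2}^2+\kappa|\Ga(t)|$ are conserved.
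\end{proposition}

In the rest of this section, $\Ga$ is the radial graph of $\rho$, and $|\rho|_7\leq c_0$ for a small constant $c_0$. If the enclosed region has the volume and the barycenter of $\Om$, then Fuglede's inequality \cite{Fu} states that
\begin{equation}\label{fuglede}
|\rho|_1^2\leq C(|\Ga|-4\pi).
\end{equation}

Let $\cN$ be the Dirichlet--Neumann operator of the enclosed region, and let $\cJ=-\Delta_\Ga-2$. Let $\cO$ be either operator and let $d$ be its order. For $r\geq\frac12$ we have the tame elliptic and commutator estimates
\begin{align}
|\cO f|_r&\leq C_r\big(|f|_{r+d}+|\rho|_{r+2}|f|_3\big),\label{ell1}\\
|f|_{r+d}&\leq C_r\big(|\cO f|_r+|f|_0+|\rho|_{r+2}|f|_3\big),\label{ell2}\\
|[D_t,\cO]f|_r&\leq C_r\big(|u|_5|f|_{r+d}+(|u|_{r+d}+|u|_5|\rho|_{r+2})|f|_3\big),\label{comm}
\end{align}
where the terms containing $|f|_3$ may be omitted if $r\leq3$. Differentiating the corresponding Dirichlet integrals gives
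\begin{equation}\label{dform}
\Big|\frac d{dt}(\cO f,f)-2(\cO f,D_tf)\Big|\leq C|u|_5|f|_{d/2}^2 .
\end{equation}
See \cite{SZ1} for the commutator formulas and mapping properties, and \cite{IPTT} for tame estimates for the Dirichlet and Neumann problems. Observe that $[D_t,\cO]$ depends only on the values of $u$ on $\Ga$.

The first variation of the mean curvature along a vector field $V$ is
\begin{equation}\label{varA}
\cA'[V]=-(\Delta_\Ga+|\II|^2)(V\cdot N)+V\cdot\nabla_\Ga\cA .
\end{equation}
The mean curvature is linear in the second derivatives of a parametrization, with coefficients that depend on the first derivatives. Hence the second variation $\cA''[V,V]$ is a sum of contractions of $\nabla_\Ga V\otimes\nabla_\Ga^2V$ and of $\II\otimes\nabla_\Ga V\otimes\nabla_\Ga V$, with coefficients polynomial in $N$.

\section{Analysis of the boundary}\label{boundary}

Let $\Sigma(t)=\Om(t)\setminus\overline B_{1/2}$. The field $e=u-K\om$ is the part of the velocity that is due to the presence of the boundary. The point of the next result is that no derivative of the vorticity appears in its hypotheses.

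\begin{proposition}\label{outer}
There are $\ve_0>0$ and constants $C_m$ with the following property. Let $\kappa\geq1$ and $\ve\leq\ve_0$, and consider a smooth solution of \eqref{fb} on a time interval contained in $[0,1]$. Assume that $u_0$ is tangent to $\partial\Om$, that $\om(0)$ is supported in $B_{1/5}$, and that $\|\om(t)\|_{L^4}\leq\ve$ on this interval. Then $\om(t)$ is supported in $B_{1/4}$, $\Ga(t)$ is a radial graph, and
\begin{align}
\|u\|_{W^{1,4}(\Om(t))}+\|u\|_{H^m(\Sigma(t))}+\sqrt\kappa\,|\rho|_m&\leq C_m\ve\quad\text{for all }m,\label{o1}\\
\sqrt\kappa\,\|Qu\|_{L^2}+\kappa|\rho|_1&\leq C_0\ve,\label{o2}\\
\|e\|_{L^2(B_{3/4})}+\|\partial_te\|_{L^2(B_{3/4})}&\leq C_0\ve.\label{o3}
\end{align}
\end{proposition}

\begin{proof}
For $i\geq1$ put
\[
\fn_i=\ve+\|u\|_{H^{3i+3}(\Sigma(t))}+\sqrt\kappa\,|\rho|_{3i+4}.
\]
We argue by continuity, assuming that $\om$ is supported in $B_{1/4}$, that $\Ga(t)$ is a radial graph, and that $\fn_1\leq c_0$.

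\emph{Step 1: low norms.} As $u_0$ is tangent to $\partial\Om$, it has zero momentum and $\|u_0\|_{L^2}\leq C\ve$. The barycenter is thus fixed, and conservation of energy together with \eqref{fuglede} gives
\begin{equation}\label{low}
\|u\|_{L^2}+\sqrt\kappa\,|\rho|_1\leq C\ve .
\end{equation}
The components of $u$ are harmonic for $|x|>\frac14$. So all derivatives of $u$ are $O(\ve)$ on $\frac13\leq|x|\leq\frac34$, and $\fn_i(0)\leq C_i\ve$. The Calder\'on--Zygmund inequality gives $\|u\|_{W^{1,4}(B_{3/4})}\leq C\ve$. In particular the support of $\om$ moves with speed $O(\ve)$ and does not reach $\partial B_{1/4}$.

\emph{Step 2: the equation for the curvature.} Write $p=p_0+\kappa\cA_H$, where $\cA_H$ is the harmonic extension of $\cA$, $\Delta p_0=-\dive(u\cdot\nabla u)$, and $p_0=0$ on $\Ga$. Then $\|\nabla p_0\|_{L^2}\leq\|u\cdot\nabla u\|_{L^2}\leq C\fn_1^2$. Near $\Ga$ the source $-\partial_au_b\partial_bu_a$ is bounded in $H^{3i+2}$ by $C_i\fn_1\fn_i$. Local regularity up to the boundary therefore yields
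\[
|\partial_Np_0|_{3i+5/2}\leq C_i\fn_1\fn_i .
\]
Let $g=\cA-2$ and $f=D_tg=\cA'[u]$. Since $D_tf=\cA'[-\nabla p]+\cA''[u,u]$, formula \eqref{varA} gives $D_tf=-\kappa\cJ\cN g+R$, where
\[
R=\kappa(|\II|^2-2)\cN g-\kappa|\nabla_\Ga g|^2+(\Delta_\Ga+|\II|^2)\partial_Np_0+\cA''[u,u].
\]
The first two terms are quadratic in $\sqrt\kappa\rho$ and involve at most three derivatives of $\rho$ in each factor. The last involves at most two derivatives of $u$, and $|u|_{3i+5/2}\leq C_i\fn_i$. By Moser's inequalities, $|R|_{3i+1/2}\leq C_i\fn_1\fn_i$.

\emph{Step 3: proof of \eqref{o1}.} Put $g_i=(\cJ\cN)^ig$ and $f_i=(\cJ\cN)^if$. Apply \eqref{ell1} and \eqref{comm} to one factor at a time, and interpolate the resulting products between the norms in $\fn_1$ and those in $\fn_i$. This gives
\[
\sqrt\kappa\,|D_tg_i-f_i|_2+|D_tf_i+\kappa\cJ\cN g_i|_{1/2}\leq C_i\fn_1\fn_i .
\]
Define
\[
\cE_i=(\cN f_i,f_i)+\kappa(\cJ\cN g_i,\cN g_i).
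\]
When we differentiate $\cE_i$ using \eqref{dform} and \eqref{comm}, the two terms $\mp2\kappa(\cN f_i,\cJ\cN g_i)$ cancel. Hence $|\dot\cE_i|\leq C_i\fn_1\fn_i^2$, and clearly $|\cE_i|\leq C_i\fn_i^2$.

Conversely, by \eqref{ell2}, $\cE_i$ controls $|f|_{3i+1/2}^2+\kappa|g|_{3i+2}^2$. The mean curvature equation then controls $\sqrt\kappa|\rho|_{3i+4}$. The identity $f=\cA'[u]$ is an elliptic equation for $u\cdot N$, and it controls $|u\cdot N|_{3i+5/2}$. As $u$ is a harmonic gradient for $|x|>\frac14$, the Neumann estimate controls $\|u\|_{H^{3i+3}(\Sigma)}$. Each of these estimates holds up to errors that are linear in norms of $u$ and $\sqrt\kappa\rho$ of strictly lower order than those in $\fn_i$. Interpolation with \eqref{low} absorbs the errors, so
\[
\fn_i^2\leq C_i\cE_i+C_i'\ve^2 .
\]
Gr\"onwall's inequality now gives $\fn_i\leq C_i\ve$. For $i=1$ this closes the continuity argument if $\ve_0$ is small, and \eqref{o1} follows.

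\emph{Step 4: proof of \eqref{o2}.} Let $v=Pu$ and $Qu=\nabla\Phi$. The energy of the waves,
\[
\cE_w=\tfrac12\|\nabla\Phi\|_{L^2}^2+\kappa(|\Ga|-4\pi),
\]
vanishes at $t=0$, and $\cE_w+\frac12\|v\|_{L^2}^2$ is constant. The field $\partial_tv+\om\times u$ is a gradient, so
\[
\frac d{dt}\frac12\|v\|^2_{L^2}=\int_{\Om(t)}\nabla\Phi\cdot(\om\times v)+\frac12\int_\Ga|v|^2u\cdot N=\int_\Ga\big(\Pi+\tfrac12|v|^2\big)u\cdot N,
\]
where $\nabla\Pi=Q(\om\times v)$. Let $\Psi$ be the function $\Pi+\frac12|v|^2$ on $\Ga$, viewed on $\partial\Om$ and normalized to have mean zero there. With $\varrho=\frac13((1+\rho)^3-1)$, which also has mean zero, we obtain
\begin{equation}\label{Ew}
\dot\cE_w=-\int_{\partial\Om}\Psi\,\partial_t\varrho .
\end{equation}

We claim that $|\Psi|_0+|\partial_t\Psi|_0\leq C\ve^2$. Indeed, $v$ and $\Pi$ are obtained from $K\om$ and $\Delta^{-1}\dive(\om\times v)$ by adding solutions of Neumann problems that cancel their normal components. The sources are supported in $B_{1/4}$, so near $\Ga$ all derivatives of these potentials are controlled by weak norms of the sources. By \eqref{o1}, $\rho$ and $\partial_t\rho$ are $O(\ve)$ in every norm. It remains to bound the time derivatives of the sources. We have $\partial_tK\om=-\PP(\om\times u)=O(\ve^2)$ in $L^4$, hence $\partial_tv=O(\ve^2)$ in $L^4$, and $v=O(\ve)$ in $W^{1,4}$. Therefore
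\[
\partial_t(\om\times v)=-\curl(\om\times u)\times v+\om\times\partial_tv
\]
is $O(\ve^3)$ in $H^{-1}$, as one sees by moving the curl onto $v$ and the test function. This proves the claim.

Integrating \eqref{Ew} by parts in time and using \eqref{fuglede}, we get
\[
\sup\cE_w\leq C\ve^2\sup|\rho|_0\leq C\ve^2\big(\sup\cE_w/\kappa\big)^{1/2}.
\]
Thus $\cE_w\leq C\ve^4/\kappa$, which gives \eqref{o2}.

\emph{Step 5: proof of \eqref{o3}.} By \eqref{o1} and \eqref{o2}, $\kappa|g|_{-1}\leq C\kappa|\rho|_1\leq C\ve$. The Poisson kernel is smooth when its pole stays in $B_{3/4}$, so $\kappa\nabla\cA_H=O(\ve)$ there. Consequently $\partial_tu=-u\cdot\nabla u-\nabla p$ is $O(\ve)$ in $L^2(B_{3/4})$. The same bound holds for $\partial_tK\om$, $u$ and $K\om$.
\end{proof}

\begin{corollary}\label{cont}
Suppose that the hypotheses of proposition \ref{outer} hold on $[0,t_*)$ and that $\|\om\|_{H^3}\leq\Lambda$ there. Then all $C^m$ norms of $u$ and $\rho$ are bounded in terms of $\Lambda$ and the norms of $u_0$, and the solution extends smoothly beyond $t_*$.
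\end{corollary}

\begin{proof}
On the support of $\om$ we have $u=K\om+e$, and $e$ is harmonic, with all derivatives bounded in $B_{1/2}$. The usual energy estimate for \eqref{vort} gives $\frac d{dt}\|\om\|_{H^m}\leq C_m(1+\Lambda)\|\om\|_{H^m}$. Together with \eqref{o1}, this bounds all spatial derivatives. The equations bound the time derivatives, so the solution has a smooth limit at $t_*$, to which proposition \ref{lwp} applies.
\end{proof}

\section{A new system of equations}\label{system}

\subsection{The exterior field}
Let $\mathcal V\subset L^2(B_{3/4})$ be the closed subspace of fields with zero divergence and curl. Fix a cutoff $\chi_1$, supported in $B_{2/3}$ and equal to one on $B_{1/2}$, and put
\[
\Ext e=-\curl\Big(\chi_1(x)\,x\times\int_0^1s\,e(sx)\,ds\Big).
\]
The field $\Ext e$ is divergence free and equals $e$ on $B_{1/2}$, and $\Ext$ is continuous from $\mathcal V$ to $C_c^\infty(\RR^3)$. For $T\leq1$, let $\fB$ be the set of fields $b(t)=\Ext e(t)$, $0\leq t\leq T$, such that
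\[
\|e(0)\|_{\mathcal V}\leq C_0\ve,\qquad \|e(t)-e(s)\|_{\mathcal V}\leq C_0\ve|t-s|,
\]
with $C_0$ as in \eqref{o3}. It is a convex compact subset of $C^0([0,T]\times\RR^3)$, and on it the topologies of all the spaces $C^0C^m$ agree. We fix $\ve\leq\ve_0$ once and for all, so small that $|\nabla b|\leq\frac1{100}$ for $b\in\fB$. We shall study the equation
\begin{equation}\label{model}
\partial_t\om+\curl\big(\om\times(K\om+b)\big)=0\quad\text{in }[0,T]\times\RR^3,
\end{equation}
in which $b\in\fB$ is prescribed.

\begin{theorem}\label{core}
There are $T\in(0,1]$, times $t_i\uparrow T$ and numbers $h_i\to\infty$ with the following property. For each $j\geq1$ and $b\in\fB$, equation \eqref{model} has a solution $\om_j[b]\in C^0H^\infty$, depending continuously on $b$, and there is a family of particle trajectories $X_j[b](t,y)$ of $K\om_j+b$, such that:

(a) $\om_j$ is supported in $B_{1/5}$ and $\|\om_j(t)\|_{L^4}\leq\ve/3$.

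(b) For each $i$ and $m$, $\om_j(t)$ is bounded in $C^m$ for $t\leq t_i$.

(c) $|\om_j(t_i,X_j(t_i,0))|\geq h_i/2$ for $j\geq i$.

(d) The maps $X_j$ are equicontinuous on $[0,T]\times\RR^3$, and $|X_j(t,0)|\leq\frac1{20}$. For each $r>0$ and $m$, $\om_j(t)$ is bounded in $C^m$ outside $B_r(X_j(t,0))$.

\noindent All bounds are uniform in $j$ and $b$.
\end{theorem}

The proof occupies the rest of this section and the next two.

\subsection{Lagrangian form}
Fix a cutoff $0\leq\chi\leq1$, supported in $B_{1/8}$ and equal to one on $B_{1/16}$. We consider pairs $(X,\nu)$, where $X-\id\in C^1H^\infty$ and $\nu\in H^\infty$ is a vector field independent of time. The Lagrangian label is denoted by $y$. Put
\[
F=DX,\qquad G=F^TF,\qquad M=\dot FF^{-1},\qquad \Theta=\curl(\chi\nu),\qquad \cM(X)=F^T(\dot X-b\circ X),
\]
and
\begin{gather*}
\|(X,\nu)\|_m=\|X-\id\|_{C^1H^m}+\|\nu\|_{H^m},\\
\res(X,\nu)=\|\PP(\cM(X)-\chi\nu)\|_{C^0H^4}+\|\nabla\Delta^{-1}(\det F-1)\|_{C^1H^4}.
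\end{gather*}
The last expression is finite because $\det F-1$ is a divergence.

We call $(X,\nu)$ a \emph{Lagrangian solution} if its residual vanishes; we do not require $X(0)=\id$. In that case $X(t)$ is a volume preserving diffeomorphism and $U=\dot X\circ X^{-1}-b$ is divergence free. Taking the curl of $\cM(X)=F^TU\circ X$ gives Cauchy's formula
\begin{equation}\label{cauchy}
\om\circ X=F\Theta,\qquad \om=\curl U .
\end{equation}
Hence $\om$ solves \eqref{model}, $U=K\om$, and $M=\nabla(U+b)\circ X$.

\subsection{The linear two-point problem}
For fixed $y$ and a curve $z\in H^1([0,T],\RR^3)$ with $z(T)=0$, define the index form
\[
\cI[z]=\int_0^T\big(|F\dot z|^2+(\Theta\times z)\cdot\dot z\big)\,dt .
\]

\begin{definition}
Let $L\geq0$ be given. The pair $(F,\Theta)$, or $(X,\nu)$, is \emph{$\gamma$-coercive} if for all $y$ and all such $z$,
\[
\cI[z]+L\chi(y)|z(0)|^2\geq\gamma\int_0^T|\partial_t(Fz)|^2dt .
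\]
\end{definition}

If $F^{\pm1}$, $\dot F$ and $\Theta$ are bounded by $\Lambda\geq2$, then Poincar\'e's inequality gives
\begin{equation}\label{poinc}
\int_0^T|\dot z|^2dt\leq\Lambda^C\int_0^T|\partial_t(Fz)|^2dt .
\end{equation}
It follows that a change of size $\delta\leq\Lambda^{-C}$ in $F$, $\dot F$ and $\Theta$ changes $\gamma\leq1$ by at most $\Lambda^C\delta$.

\begin{lemma}\label{linear}
Let $(F,\Theta)$ be $\frac18$-coercive, let $\Lambda_m\geq2$ bound $L$, $\|\Theta\|_{C^m}$ and $\|F^{\pm1}\|_{C^1C^m}$, and let $\iota\in\{0,1\}$. For each divergence free $f\in C^0H^m$ there is a unique divergence free $z\in C^1H^m$ such that
\begin{equation}\label{twopoint}
\PP\big[G\dot z+\Theta\times(z-\iota z(0))-L\chi z(0)\big]=f,\qquad z(T)=0 .
\end{equation}
It satisfies $\|z\|_{C^1H^m}\leq\Lambda_m^{C(m)}\|f\|_{C^0H^m}$ and $\|\dot z\|_{C^1H^m}\leq\Lambda_m^{C(m)}\|f\|_{C^1H^m}$.
\end{lemma}

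\begin{proof}
Regard the left side as a bounded operator acting on $\dot z\in L^2([0,T],\PP L^2)$, and pair it with $\dot z$. Since $\int_0^T\dot z=-z(0)$, the term containing $\iota$ drops out, and the result is
\[
\int_{\RR^3}\big(\cI[z]+L\chi|z(0)|^2\big)\,dy .
\]
By \eqref{poinc} this is at least $\Lambda_0^{-C}\|\dot z\|_{L^2L^2}^2$, so the Lax--Milgram theorem applies. A derivative in $y$ commutes with $\PP$ and $\partial_t$. It therefore solves the same problem, with a source containing only lower derivatives of $z$ and $\dot z$. Difference quotients and induction bound $\dot z$ in $L^2H^m$, and hence $z$ in $C^0H^m$. The same argument at a fixed time shows that $\PP G(t)$ is invertible on $\PP H^m$, with an inverse of polynomial size which is $C^1$ in $t$. Solving \eqref{twopoint} for $\dot z$ gives both estimates.
\end{proof}

\subsection{Correction of approximate solutions}

\begin{proposition}\label{correct}
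There are numbers $q_0$, $k_*$, $C_m$, $D_m$, independent of $T\leq1$ and $b\in\fB$, with the following property. Let $k\geq k_*$ and $L\leq k$. Suppose that the Fourier transforms of $Y(t)-\id$ and $\nu$ vanish outside $B_{k^2}$, that $(Y,\nu)$ is $\frac18$-coercive, and that
\[
\|(Y,\nu)\|_0\leq k^2,\qquad |(DY)^{-1}|\leq k,\qquad \res(Y,\nu)\leq k^{-q_0}.
\]
Then there is a Lagrangian solution $(\widetilde Y,\widetilde\nu)$, depending continuously on $(Y,\nu,b)$, such that
\begin{gather}
\|\widetilde Y-Y\|_{C^1H^3}+\|\widetilde\nu-\nu\|_{H^3}\leq k^{q_0/2}\res(Y,\nu),\label{close}\\
\|(\widetilde Y,\widetilde\nu)\|_m\leq C_mk^{D_m}\quad\text{for all }m.\label{poly}
\end{gather}
\end{proposition}

\begin{proof}
Let $F=DY$, and note that $\|(Y,\nu)\|_m\leq C_mk^{2m+2}$. We look for $\widetilde Y=Y+Fz$ and $\widetilde\nu=\nu+Lz(0)$, where $z\in C^1H^3$ is a zero of
\[
\cF(z)=\Big(\PP\big[\cM(\widetilde Y)-\chi\widetilde\nu\big],\ \nabla\Delta^{-1}(\det D\widetilde Y-1),\ \PP z(T)\Big).
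\]
The target space is $C^0\PP H^3\times C^1(I-\PP)H^3\times\PP H^3$.

This map loses no derivatives. Indeed, $\curl(D\zeta^T\zeta')=\sum_l\nabla\zeta_l'\times\nabla\zeta_l$, so $(\zeta,\zeta')\mapsto\PP(D\zeta^T\zeta')$ is a bounded bilinear map on $H^3$. Likewise, $\det(I+D\zeta)-1$ is a sum of multilinear forms in $D\zeta$, each of which lies in $H^2$ and is the divergence of an $L^2$ field. Finally, $\zeta\mapsto b\circ(\id+\zeta)$ is smooth on $H^3$, with polynomial bounds. Thus $\cF$ is smooth, and on the unit ball each of its derivatives is bounded by a power of $k$.

The variation of $\cM$ in the direction $Fz$ is $G\dot z+\curl\cM(Y)\times z+\nabla(\cM(Y)\cdot z)$, and that of the determinant is $\dive(z\det F)$. Therefore
\[
D\cF(0)z=\Big(\PP\big[G\dot z+\curl\cM(Y)\times z-L\chi z(0)\big],\ (I-\PP)(z\det F),\ \PP z(T)\Big).
\]
Replacing $\curl\cM(Y)$ by $\Theta$ and $\det F$ by $1$ changes this operator by $O(\res(Y,\nu))$. The resulting operator has an inverse of norm at most $k^C$: subtract from $z$ the prescribed gradient part and terminal value, and apply lemma \ref{linear} with $\iota=0$. The exponent $C$ is absolute. If $q_0$ is large, it follows that $z\mapsto z-D\cF(0)^{-1}\cF(z)$ is a contraction on a ball of radius $k^C\res(Y,\nu)$. Its fixed point $z$ satisfies \eqref{close}, and $\|D\cF(z)^{-1}\|\leq k^C$.

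For \eqref{poly}, observe that the translate $z(\cdot+a)$, $a\in\RR^3$, solves the same problem with $Y-\id$, $\nu$, $\chi$ and $b$ translated by $a$. These translated data are smooth functions of $a$, and each of their derivatives is bounded by a power of $k$. By the implicit function theorem, $a\mapsto z(\cdot+a)$ is smooth with values in $C^1H^3$. Its derivative of order $m$ at $a=0$ is $D\cF(z)^{-1}$ applied to a polynomial expression in derivatives of lower order and in derivatives of the data. Induction on $m$ gives \eqref{poly}. Continuous dependence holds in $C^1H^3$ by the contraction principle, and in all higher norms by interpolation with \eqref{poly}.
\end{proof}

\section{Analysis of the waves}\label{waves}

\subsection{Plane waves}
Given a matrix $M(t)$, a \emph{wave for $M$} is a pair of nonzero vectors $(\xi,v)$ such that
\begin{equation}\label{kelvin}
\dot\xi=-M^T\xi,\qquad \dot v=-Mv+\varpi\xi,\qquad \xi\cdot v=0,\qquad\varpi=\frac{2\,\xi\cdot Mv}{|\xi|^2}.
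\end{equation}
Its \emph{frame} is $E_1=\xi/|\xi|$, $E_2=v/|v|$, $E_3=E_1\times E_2$. Its \emph{couplings} $\alpha,\beta$ are defined by
\[
\alpha=E_1\cdot ME_2,\qquad\alpha\beta=E_3\cdot ME_2 .
\]
Suppose that $M$ comes from a Lagrangian solution, along a trajectory that stays in $B_{1/2}$. There $\curl b=0$, so $(M-M^T)v=\om\times v$. With $\xi=F^{-T}n$ for a constant vector $n$, and $v=Fc$, formula \eqref{cauchy} turns \eqref{kelvin} into
\begin{equation}\label{label}
\cL c:=\partial_t(Gc)+\Theta\times c=\varpi n,\qquad c\cdot n=0 .
\end{equation}

\subsection{The initial flow and the scales}
Choose a divergence free $\nu_0\in C_c^\infty(B_{1/16})$ which equals $(0,y_1,0)$ near the origin. After replacing it by $r\nu_0(y/r)$ with $r$ small, we may assume that $\|\curl\nu_0\|_{L^4}\leq\ve/5$. The classical energy method \cite{MB} solves \eqref{model} with initial velocity $K\om=\nu_0$ on a time interval independent of $b\in\fB$. The solution is bounded in every $H^m$ and is continuous in $b$. With $X_0$ the flow that starts from the identity, $(X_0,\nu_0)$ is a Lagrangian solution.

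We have $F_0=I+O(T)$, and $\dot F_0$ and $\Theta_0$ are bounded. We can therefore fix $T$ so small that
\[
|X_0-\id|\leq\tfrac1{40},\qquad\|\om_0\|_{L^4}\leq\ve/4,\qquad |M_0(t,y)-\nabla\nu_0(0)|\leq\tfrac1{50}\ \text{ for $y$ near }0,
\]
and that $(X_0,\nu_0)$ is $\frac12$-coercive with $L=0$. We also require that solutions of \eqref{kelvin} for $M_0(\cdot,y)$, with $y$ near $0$, change direction by at most $\frac1{100}$ on $[0,T]$. Enlarge the constants $C_m$ in \eqref{poly} so that they bound $\|(X_0,\nu_0)\|_m$.

Given a large number $\la_1$, set
\[
\la_j=\la_1^{2^{j-1}},\quad k_j=e^{\la_j},\quad h_j=e^{\la_j^{3/4}},\quad\ell_j=h_j^{-4},\quad t_j=T-h_j^{-1/3},\quad L=h_1^2 .
\]
The $j$th wave will have frequency $k_j$, shear $h_j$, and support of radius $\ell_j$. Since $\la_{j+1}=\la_j^2$, for every fixed $C$ we have
\begin{equation}\label{scales}
\la_{j+1}^C+k_{j-1}^C=h_j^{o(1)},\qquad h_j=k_j^{o(1)}.
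\end{equation}

\begin{notation}
The symbols $o$ and $O$ refer to $\la_j\to\infty$. They are uniform in $j$ and $b$, but may depend on the number of derivatives or of iterations under consideration. We write $O(k^{-\infty})$ for a quantity that is $O(k^{-q})$ for every fixed $q$.
\end{notation}

\noindent\textbf{Induction hypothesis $(H_j)$.}
{\it (i) $(X_j,\nu_j)$ is a Lagrangian solution, continuous in $b$, with
\[
\|(X_j,\nu_j)\|_m\leq C_mk_j^{D_m}\ \text{ for all }m,\qquad|X_j-\id|\leq\tfrac1{40}+\textstyle\sum_{1\leq i\leq j}k_i^{-1/2}.
\]

(ii) It is $\gamma_j$-coercive, where $\gamma_j=\frac12-\sum_{1\leq i\leq j}h_i^{-1/2}$.

(iii) If $j\geq1$, there is a wave $(\xi,v)$ for $M_{j-1}(t,0)$, continuous in $b$, such that
\[
|M_j(t,0)-M_{j-1}(t,0)-v\otimes\xi|\leq k_j^{-1/4}\quad\text{for }t_j\leq t\leq T.
\]
At time $T$ it satisfies $|\xi||v|=h_j$, and its couplings satisfy
\[
|\alpha_j-1|\leq\tfrac14+\textstyle\sum_{1\leq i\leq j}\la_i^{-5},\qquad\tfrac12\leq\la_j^6\beta_j\leq2 .
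\]}

$(H_0)$ holds by construction. We take $\la_1$ so large that these conditions imply $|X_j-\id|\leq\frac1{20}$, $\gamma_j\geq\frac14$ and $\frac12\leq\alpha_j\leq2$.

\subsection{Amplification}

\begin{lemma}\label{amplify}
Assume $(H_0),\dots,(H_{j-1})$, let $\la_j$ be large, and let $\cL$ be formed with $(X_{j-1},\nu_{j-1})$. There are a unit vector $n$, a time $t'$, a nondecreasing weight $w:[t',T]\to(0,1]$, and a solution $(c,\varpi)$ of \eqref{label} for $t\geq t'$, $|y|\leq\ell_j$, all continuous in $b$, such that:

(a) For each $y$, the solution operator of \eqref{label} from time $s$ to time $t\geq s$ has norm at most $h_j^{o(1)}w(t)/w(s)$.

(b) $\varpi>0$ and $|c|+\varpi\leq h_j^{1+o(1)}w$. Every $y$-derivative of $c$, $\dot c$ and $\varpi$ is bounded by $k_j^{o(1)}w$.

(c) At $y=0$, the corresponding wave satisfies the conditions at time $T$ in (iii) of $(H_j)$.

(d) If $j=1$, then $t'=0$ and $w=1$. If $j\geq2$, then $t'>t_{j-1}$, and there is a $t''\in(t'+h_j^{-1},t_j)$, continuous in $b$, with $w(t'')=O(k_j^{-\infty})$.
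\end{lemma}

\begin{proof}
Let $j=1$. Take $E_2=(1,0,0)$. The component of $M_0(T,0)E_2$ orthogonal to $E_2$ is within $\frac1{50}$ of $(0,1,0)$. Choose the unit vector $E_1\perp E_2$ so that this component equals $\alpha(E_1+\la_1^{-6}E_3)$ with $\alpha>0$. Take the wave at $y=0$ whose directions at time $T$ are $E_1,E_2$, and use the same $n$ and $c(T)$ for the other labels. By the choice of $T$, $\xi\cdot Mv>0$ throughout. All coefficients are bounded, so the assertions follow after normalizing $|\xi||v|=h_1$.

Now let $j\geq2$. Write $h=h_{j-1}$, $\alpha=\alpha_{j-1}$, $\beta=\beta_{j-1}$, and let $E_i(t)$ be the frame of the preceding wave. We abbreviate $O(h^{-1/2+o(1)})$ to $O_*$.

\emph{Step 1: the coefficients.} Put $S(t)=M_{j-2}(t,0)$ and $S_{il}=E_i\cdot SE_l$. Since $\partial_tU=-\PP(\om\times(U+b))$ and $b$ is Lipschitz in time, both $S$ and its Lipschitz constant are $h^{o(1)}$, by (i) and \eqref{scales}. Equation \eqref{kelvin} gives
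\begin{equation}\label{frame}
\dot E_1=-S_{12}E_2-S_{13}E_3,\qquad\dot E_2=S_{12}E_1-S_{32}E_3,\qquad\dot E_3=S_{13}E_1+S_{32}E_2 .
\end{equation}
Introduce the time variable $\tau$ and the function $\si$ by
\[
\tau=\tau_1+\sqrt{\alpha h}\,(t-T),\qquad \si=\beta\tau^2,\qquad\tau_0=10\beta^{-1/2},\qquad\tau_1=\la_j^3\beta^{-1/2}.
\]
A prime will denote $d/d\tau$, except in the names $t',t''$ of the times at which $\tau=\tau_0,2\tau_0$. We work on $\tau_0\leq\tau\leq\tau_1$, where $100\leq\si\leq\la_j^6$. Note that $\tau_1=h^{o(1)}$ and $T-t'=O_*$, which gives the inequalities between times in (d). On this interval, for $|y|\leq\ell_j$, (iii) and the bound $|\nabla_yM_{j-1}|\leq k_{j-1}^C$ give
\begin{equation}\label{Mform}
M_{j-1}(t,y)=h(1+O_*)E_2\otimes E_1+S+O(h^{-1}),\qquad S_{12}=\alpha+O_*,\quad S_{32}=\alpha\beta+O_* .
\end{equation}

\emph{Step 2: the reduced equations.} Let $\delta=\sqrt{\alpha/h}$, and write the new wave as
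\[
\xi=\xi_1E_1+\delta\xi_2E_2+\xi_3E_3,\qquad v=\delta v_1E_1+v_2E_2+\delta v_3E_3 .
\]
Insert \eqref{frame} and \eqref{Mform} into \eqref{kelvin}, using $d/dt=(\alpha/\delta)\,d/d\tau$. In the $E_2$ component of the equation for $\xi$, the two terms $\mp S_{12}\xi_1$ cancel and the two terms $-S_{32}\xi_3$ add. Up to linear terms with coefficients $O_*$, we obtain
\[
\xi_1'=-\xi_2,\qquad\xi_2'=-2\beta\xi_3,\qquad\xi_3'=0 .
\]
The solution operator of this nilpotent system is $h^{o(1)}$. Choose $n$ so that $(\xi_1,\xi_2,\xi_3)=(\si,-\si',1)$ at $(T,0)$; we shall rescale $n$ to unit length at the end. Then, for all times and labels under consideration,
\[
(\xi_1,\xi_2,\xi_3)=(\si,-\si',1)+O_* .
\]
The constraint $\xi\cdot v=0$ determines $v_3$. Again up to linear terms in $(v_1,v_2)$ with coefficients $O_*$, we find
\begin{equation}\label{reduced}
v_1'=-2v_2+\frac{\si\varpi}\alpha,\qquad v_2'=-v_1,\qquad v_3=-\si v_1+\si'v_2,\qquad\frac\varpi\alpha=2\,\frac{(\si+\beta)v_2-\si'v_1}{1+\si^2}.
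\end{equation}

\emph{Step 3: growth.} Put $l=-v_1/v_2$ and $r=\si l+\si'/2$. As long as $r$ is bounded, \eqref{reduced} gives
\[
l'+l^2=\frac{2(1-\beta\si)-2\si\si'l}{1+\si^2}+O_* .
\]
Using $\si'^2=4\beta\si$ and $r^2=\si^2l^2+\si\si'l+\beta\si$, this becomes
\begin{equation}\label{riccati}
\si r'=2-r^2+\frac{2(\si'r-\beta\si-1)}{1+\si^2}+O_* .
\end{equation}
Choose the solution with $v_2=1$ and $r=1.4$ at $\tau_0$, for every $y$. For $1.3\leq r\leq1.5$ and $\si\geq100$, the fraction in \eqref{riccati} is less than $0.03$ in absolute value. So $r$ remains in $[1.3,1.5]$, and $v_2$ remains positive. On this interval the right side of \eqref{riccati}, without its error term, has $r$-derivative at most $-2$. Hence $r=r_0+O_*$, where $r_0$ solves \eqref{riccati} without the error term and does not depend on $y$. Define
\[
w(\tau)=\exp\Big(-\int_\tau^{\tau_1}\frac{r_0}\si\Big).
\]
Since $v_2'/v_2=l+O_*=r/\si-1/\tau+O_*$, we have
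\begin{equation}\label{v2}
v_2=\frac{\tau_0}\tau\,\frac{w(\tau)}{w(\tau_0)}\,(1+O_*).
\end{equation}
Moreover,
\[
-\log w(2\tau_0)\geq\frac{1.3}\beta\Big(\frac1{2\tau_0}-\frac1{\tau_1}\Big)\geq\frac1{20\sqrt\beta}\geq\frac{\la_j^{3/2}}{40},
\]
which proves (d). Finally, $\si+\beta+\si'l=\si-\beta+2r/\tau\geq99$, so $\varpi>0$ by \eqref{reduced}.

\emph{Step 4: other solutions.} Let $(\tilde v_1,\tilde v_2)$ be any solution, and let $\mathsf W=\tilde v_1v_2-v_1\tilde v_2$ be its Wronskian with the chosen one. The trace of the system \eqref{reduced} is $-2\si\si'/(1+\si^2)+O_*$. Hence $|\mathsf W|$ never exceeds twice its value at an earlier time. Also
\[
(\tilde v_2/v_2)'=-(1+O_*)\mathsf W/v_2^2,\qquad \tilde v_1=\mathsf W/v_2-l\tilde v_2 .
\]
By \eqref{v2}, $v_2$ is nondecreasing up to a factor $h^{o(1)}$. Integrating, we find that $(\tilde v_1,\tilde v_2)$ grows between times $s$ and $t$ by a factor at most $h^{o(1)}w(t)/w(s)$. Passing between $(v_1,v_2)$ and $c$ costs a factor $k_{j-1}^C=h_j^{o(1)}$, and (a) follows.

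Rescale $n$ to unit length, and multiply $c$ by a positive constant so that $|\xi||v|=h_j$ at $(T,0)$. The first bound in (b) follows from \eqref{v2}. The others follow by differentiating \eqref{label} in $y$ and using (a) in Duhamel's formula.

\emph{Step 5: the new couplings.} The couplings do not depend on these normalizations, so we compute with the variables of step 2 at $(T,0)$. Up to errors $O_*v_2$, the components of $\xi\times v$ along $E_1$ and $E_3$ are $-v_2$ and $\si v_2$, and those of $Mv$ are $\alpha v_2$ and $\alpha\beta v_2$. The components along $E_2$ are $\delta(v_1-\si v_3+O_*v_2)$ and $\alpha\delta^{-1}(v_1+O_*v_2)$, respectively. Using \eqref{reduced}, we get
\begin{align*}
\alpha_j&=\frac{\xi\cdot Mv}{|\xi||v|}=\alpha\,\frac{\si+\beta+\si'l}{\sqrt{1+\si^2}}+O_*,\\
\alpha_j\beta_j&=\frac{(\xi\times v)\cdot Mv}{|\xi||v|^2}=\alpha\,\frac{l^2(1+\si^2)+\si\si'l+\beta\si-1}{\sqrt{1+\si^2}}+O_*=\alpha\,\frac{r^2+l^2-1}{\sqrt{1+\si^2}}+O_* .
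\end{align*}
Here $\si=\la_j^6$ and $l=o(1)$. Thus $\alpha_j=\alpha+O(\la_j^{-6})$ and $\la_j^6\beta_j=r^2-1+o(1)\in[\frac12,2]$, which is (c).
\end{proof}

\section{Successive approximations}\label{successive}

\subsection{The inductive step}
We now add the wave of lemma \ref{amplify} to $X_{j-1}$. It is switched on while it is still $O(k_j^{-\infty})$, so the switching produces a negligible error. All other errors are reduced by an iteration, and what remains is removed by proposition \ref{correct}.

\begin{proposition}\label{step}
For every integer $q\geq2$ there is a number $\la(q)$ with the following property. If $\la_j\geq\la(q)$ and $(H_0),\dots,(H_{j-1})$ hold, then there is a pair $(X_j,\nu_j)$ satisfying $(H_j)$ and
\begin{equation}\label{inc0}
|X_j-X_{j-1}|\leq k_j^{-1/2},\qquad\|\om_j(t)\|_{L^4}\leq\|\om_{j-1}(t)\|_{L^4}+h_j^{-1/2}.
\end{equation}
If $j\geq2$, then in addition, for $m\leq q$,
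\begin{equation}\label{inc}
|\nabla_y^m(X_j-X_{j-1})|+|\nabla_y^m(\dot X_j-\dot X_{j-1})|+|\nabla_y^m(\nu_j-\nu_{j-1})|\leq k_j^{-1}
\end{equation}
wherever $t\leq t_{j-1}$ or $|y|\geq\ell_j$.
\end{proposition}

\begin{proof}
Write $k,h,\ell$ for $k_j,h_j,\ell_j$, and $X,\nu,F,G,\Theta,M$ for the quantities of stage $j-1$. Each fixed norm of the latter is $h^{o(1)}$, and $L=k^{o(1)}$.

\emph{Step 1: the equation for the perturbation.} Let $W(t,y)$ be divergence free, let $Z$ be its flow with $Z(0)=\id$, and put $Y=X\circ Z$. Denote the pull-back $DZ^T\mu\circ Z$ of a field $\mu$ by $Z^*\mu$. Then $\cM(Y)=Z^*(\cM(X)+GW)$. Pull-backs preserve gradients, and $\cM(X)-\chi\nu$ is a gradient. Modulo gradients, $\partial_t(Z^*\mu)=Z^*(\partial_t\mu+\curl\mu\times W)$, and $\curl(GW)\times W$ equals
\[
\cB:=F^T(W\cdot\nabla)(FW).
\]
Therefore
\begin{equation}\label{weber}
\PP\cM(Y)(t)=\PP\big[\chi\nu+GW(0)\big]+\int_0^t\PP Z^*(\cL W+\cB)\,ds .
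\end{equation}
We want $\cL W+\cB$ to be a gradient up to a small error.

\emph{Step 2: the approximate solution.} Take a smooth $2\pi$-periodic function $f(\phi)$ of mean zero with
\[
f'(0)=1,\qquad-h^{-2}\leq f'\leq1,\qquad\|f\|_{C^m}\leq C(m)h^{2m}.
\]
For instance, let $f'$ be a multiple of a narrow bump minus its mean. Let $\psi=1$ if $j=1$. If $j\geq2$, let $\psi(t)\in[0,1]$ be a rescaling of a fixed smooth function, vanishing near $t'$ and equal to one for $t\geq t''$. Put
\[
(A^0,\pi^0)=\psi(t)\chi(y/\ell)f(\phi)\,(c,\varpi).
\]
By lemma \ref{amplify}(d), $\cL A^0-\pi^0n=O(k^{-\infty})$, together with its derivatives in $(y,\phi)$.

We treat $\phi$ as an independent variable, to be set equal to $kn\cdot y$, so that $\nabla=\nabla_y+kn\partial_\phi$. Denote the average in $\phi$ by $\langle\cdot\rangle$, and the primitive of mean zero by $\partial_\phi^{-1}$. We look for
\[
W=k^{-1}A+k^{-2}\cC A+k^{-3/2}\bar A,\qquad\cC A=-\curl_y(n\times\partial_\phi^{-1}A).
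\]
Here $\bar A(t,y)$ is divergence free, while $A(t,y,\phi)$ is orthogonal to $n$, has mean zero, and is supported where $t\geq t'$ and $|y|\leq\ell/8$. The first two terms add up to $-k^{-2}\curl(n\times\partial_\phi^{-1}A)$, so $W$ is divergence free. For a scalar $\pi$ with mean zero and the same support as $A$,
\begin{equation}\label{split}
\cL W+\cB-k^{-2}\nabla\partial_\phi^{-1}\pi=k^{-1}(\cL A-\pi n-\cR_1)+k^{-3/2}(\cL\bar A-\cR_2),
\end{equation}
where
\[
\cR_1=k^{-1}(\nabla_y\partial_\phi^{-1}\pi-\cL\cC A)-k(\cB-\langle\cB\rangle),\qquad\cR_2=-k^{3/2}\langle\cB\rangle .
\]
Because $n\cdot A=0$, we have
\begin{equation}\label{transport}
W\cdot\nabla=W\cdot\nabla_y+\big(k^{-1/2}n\cdot\bar A+k^{-1}n\cdot\cC A\big)\partial_\phi .
\end{equation}
Hence every term of $\cB$ has a factor $k^{-3/2}$ or smaller. The only term with the factor $k^{-3/2}$ is $(n\cdot\bar A)G\partial_\phi A$, which has mean zero. It follows that $\cR_1$ and $\cR_2$ are sums of linear and quadratic terms, each carrying a factor $k^{-1/2}$ or smaller. Moreover, each term of $\cR_1$ contains $A$, $\dot A$ or $\pi$.

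Starting from $(A^0,\pi^0,0)$, define iterates as follows, with $\cR^i$ evaluated at the $i$th iterate. First solve the ordinary differential equation
\[
\cL(A^{i+1}-A^0)-(\pi^{i+1}-\pi^0)n=\cR_1^i,\qquad n\cdot A^{i+1}=0,\qquad(A^{i+1}-A^0)(t')=0 .
\]
Then let $\bar A^{i+1}=\dot z$, where $z$ solves \eqref{twopoint} with $\iota=1$ and right side $\int_0^t\PP\cR_2^i$. Thus
\[
\PP\cL\bar A^{i+1}=\PP\cR_2^i,\qquad\PP G\bar A^{i+1}(0)=\PP L\chi z(0).
\]
Measure $A,\dot A,\pi,\cR_1$ and their derivatives in $(y,\phi)$ in the supremum norm with weight $w^{-1}$. Measure $\bar A$ in $C^1H^m$ and $\cR_2$ in $C^0H^m$. By lemma \ref{amplify}(a) with Duhamel's formula, and by lemma \ref{linear}, both linear problems are solved with bounds $k^{o(1)}$. Products preserve the weight, since $w\leq1$. Each iteration uses finitely many more derivatives in $(y,\phi)$, and none in $t$. By induction on $i$, the difference between iterates $i+1$ and $i$ is at most $k^{-(i+1)/2+o(1)}$ in each of these norms.

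Stop at an index $i\geq1$, to be chosen in terms of $q$. Then \eqref{split} is a gradient plus
\[
k^{-1}(\cL A^0-\pi^0n+\cR_1^{i-1}-\cR_1^i)+k^{-3/2}(\cR_2^{i-1}-\cR_2^i)=O(k^{-i/2}).
\]
With $z$ taken from the last iteration, put
\[
\nu^+=\nu+k^{-3/2}Lz(0)+G(k^{-1}A+k^{-2}\cC A)\big|_{t=0,\ \phi=kn\cdot y}.
\]
The last term vanishes unless $j=1$, and it is supported where $\chi=1$. Hence $\PP(\chi\nu^+)=\PP[\chi\nu+GW(0)]$.

\emph{Step 3: the flow.} The flow $Z$ is the restriction to $\phi=kn\cdot y$ of the flow of the vector field \eqref{transport} in the variables $(y,\phi)$. All derivatives of that field are at most $k^{-1/2+o(1)}$. Therefore
\[
Z=y+k^{-1}\int_0^tA^0\,ds+O(k^{-3/2+o(1)}),
\]
and this expansion can be differentiated once in $t$ and any number of times in $(y,\phi)$. After the substitution, each derivative costs at most a factor $k$. Since $\det DY=1$, \eqref{weber} gives
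\begin{equation}\label{approx}
\|(Y,\nu^+)\|_m\leq k^{m+1}\ \text{ for each fixed }m,\qquad\res(Y,\nu^+)\leq k^{5-i/2}.
\end{equation}
Also $|Y-X|\leq k^{-1+o(1)}$. If $j\geq2$, the trajectories of $W$ do not meet the support of $A$ when $t\leq t_{j-1}$ or $|y|\geq\ell$. On this set, then, $Y-X$, $\dot Y-\dot X$ and $\nu^+-\nu$ are $O(k^{-3/2+o(1)})$, together with their derivatives in $y$.

Define
\[
a(t,y)=\partial_\phi A^0(t,y,kn\cdot y),\qquad s=\int_0^ta,\qquad\mu=Ga\big|_{t=0},
\]
and
\[
F^\circ=F(I+s\otimes n),\qquad\Theta^\circ=\Theta+n\times\mu .
\]
The expansion of $Z$ and the definition of $\nu^+$ show that
\begin{equation}\label{leading}
|DY-F^\circ|+|D\dot Y-\dot F^\circ|+|\curl(\chi\nu^+)-\Theta^\circ|\leq k^{-1/2+o(1)}.
\end{equation}
As $n\cdot s=0$, the inverse of $I+s\otimes n$ is $I-s\otimes n$. So $(F^\circ)^{\pm1}$, $\dot F^\circ$ and $\Theta^\circ$ are at most $h^{1+o(1)}$, and
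\begin{equation}\label{newM}
\dot F^\circ(F^\circ)^{-1}=M+Fa\otimes F^{-T}n .
\end{equation}

\emph{Step 4: coercivity.} Fix $y$, and let $\cI^\circ$ be the index form of $(F^\circ,\Theta^\circ)$. Given a curve $z^\circ$ vanishing at $T$, put $\zeta=n\cdot z^\circ$ and $z=z^\circ+\zeta s$. Then
\[
Fz=F^\circ z^\circ,\qquad n\cdot z=\zeta,\qquad z(0)=z^\circ(0),\qquad F^\circ\dot z^\circ=F(\dot z-\zeta a).
\]
Expand, and integrate the term $(\Theta\times z)\cdot\partial_t(\zeta s)$ by parts. There are no boundary terms, since $s(0)=0$ and $z(T)=0$. We obtain
\[
\cI^\circ[z^\circ]=\cI[z]+\int_0^T(Ga+\Theta\times s)\cdot(\zeta^2a-2\zeta\dot z)\,dt+\int_0^T\mu\cdot(\zeta\dot z-\zeta^2a-\dot\zeta z)\,dt ,
\]
where the last integral is the contribution of $n\times\mu$. Put $\varpi_1=\partial_\phi\pi^0(t,y,kn\cdot y)$. Integrating the equation for $A^0$ in time gives
\[
Ga+\Theta\times s=\mu+n\int_0^t\varpi_1+O(k^{-\infty}).
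\]
The terms with $\mu$ now combine into $-\partial_t(\zeta\,\mu\cdot z)$. Since $n\cdot a=0$, one more integration by parts yields
\begin{equation}\label{index}
\cI^\circ[z^\circ]=\cI[z]+\int_0^T\varpi_1\zeta^2\,dt+\zeta(0)\,\mu\cdot z(0)+O(k^{-\infty})\int_0^T|\dot z|^2dt .
\end{equation}

Here the shape of $f$ matters. As $\varpi>0$ and $f'\geq-h^{-2}$, we have $\varpi_1\geq-h^{-1+o(1)}$. Also $|\zeta|\leq h^{o(1)}|Fz|$. So the second term on the right of \eqref{index} is at least $-h^{-1+o(1)}\int|\partial_t(Fz)|^2$.

The third term vanishes if $j\geq2$. If $j=1$, it is bounded by $h_1^{1+o(1)}\chi|z(0)|^2\leq L\chi|z(0)|^2$, and we recall that $(X_0,\nu_0)$ is $\frac12$-coercive with $L=0$. In both cases $(F^\circ,\Theta^\circ)$ is $(\gamma_{j-1}-h^{-1+o(1)})$-coercive. By the remark after \eqref{poinc}, every pair within $k^{-1/3}$ of it, in the sense of \eqref{leading}, is $\gamma_j$-coercive.

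\emph{Step 5: the exact solution.} Truncate the Fourier transforms of $Y-\id$ and $\nu^+$ to $B_{k^2}$. By \eqref{approx}, used with $m$ large, this changes the pair by $O(k^{-\infty})$ in every norm. The truncated pair is $\frac14$-coercive by step 4, and its residual is at most $k^{6-i/2}$. For $i\geq2q_0+12$, proposition \ref{correct} applies. Let $(X_j,\nu_j)$ be the resulting Lagrangian solution. It satisfies \eqref{poly}, whose constants do not depend on $i$ or $q$. Interpolating between \eqref{close} and \eqref{poly}, we can choose $i=i(q)$ so that
\[
\|X_j-Y\|_{C^1H^{q+2}}+\|\nu_j-\nu^+\|_{H^{q+2}}\leq k^{-2}.
\]
We then take $\la(q)$ large enough for the finitely many asymptotic estimates used with these values of $i$ and $q$.

Step 3 now gives \eqref{inc} and the first part of \eqref{inc0}, and it shows that \eqref{leading} holds for $(X_j,\nu_j)$. Step 4 gives (ii) of $(H_j)$. For $t\geq t_j$ we have $a(t,0)=c(t,0)$, so (iii) follows from \eqref{newM} and lemma \ref{amplify}(c).

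By \eqref{cauchy}, $\|\om_j\|_{L^4}=\|F_j\Theta_j\|_{L^4}$. The difference $F_j\Theta_j-F\Theta$ is supported in $B_{1/8}$. It is at most $h^{2+o(1)}$ on $B_\ell$ and at most $k^{-1/3}$ elsewhere. Its $L^4$ norm is therefore at most $h^{2+o(1)}\ell^{3/4}+Ck^{-1/3}\leq h^{-1/2}$, which completes \eqref{inc0}.

Finally, the construction consists of finitely many algebraic operations, ordinary differential equations, linear problems and a Fourier truncation, followed by proposition \ref{correct}. Each of these depends continuously on $b$.
\end{proof}

\subsection{Proof of theorem \ref{core}}
Take $\la_1\geq\la(2)$, so large that $t_1>0$ and $\sum_jh_j^{-1/2}\leq\ve/12$. At stage $j$, apply proposition \ref{step} with
\[
q_j=\max\{q:\ 2\leq q\leq j+1,\ \la(q)\leq\la_j\}.
\]
Then $q_j\to\infty$, and $(H_j)$ holds for all $j$. Part (a) follows from \eqref{cauchy}, from $|X_j-\id|\leq\frac1{20}$, and from \eqref{inc0}.

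Fix $m$, $i$ and $r'>0$. Choose $j_0>i$ such that $q_j>m$ and $\ell_j<r'$ for $j\geq j_0$. The finitely many stages $j\leq j_0$ are bounded by (i), and the increments for $j>j_0$ are summable by \eqref{inc}. Hence $X_j-\id$ and $\nu_j$ are bounded in $C^{m+1}$, uniformly in $j$ and $b$, on the set where $t\leq t_i$ or $|y|\geq r'$. Since $\det F_j=1$, formula \eqref{cauchy} and the chain rule bound $\om_j$ in $C^m$ on the image of this set. This proves (b).

Each $X_j$ is Lipschitz uniformly in $b$, and the increments \eqref{inc0} are summable. So the family is equicontinuous. Given $r$, we can therefore choose $r'$ with $X_j(t,B_{r'})\subset B_r(X_j(t,0))$, and (d) follows.

For (c), note that $M_{i-1}=h_i^{o(1)}$ and $T-t_i=h_i^{-1/3}$. The $i$th wave therefore has $|\xi||v|=(1+o(1))h_i$ at time $t_i$. By (iii), the antisymmetric part of $M_i(t_i,0)$ corresponds to a vorticity of size $(1+o(1))h_i$. By \eqref{inc}, each later stage $j$ changes $M(t_i,0)$ by at most $k_j^{-1/2}$. This gives (c), after a last increase of $\la_1$. \qed

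\section{Proof of theorem \ref{main}}\label{proof}

For $b\in\fB$, let $u_{0,j}[b]$ be the unique divergence free field on $\Om$, tangent to $\partial\Om$, whose curl is $\om_j[b](0)$. Let $\cK$ be the closure in $C^\infty(\overline\Om)$ of the set of all these fields. By theorem \ref{core}(b), $\cK$ is compact. Neither $\cK$ nor $T$ depends on $\kappa$.

\subsection{Existence}
The datum $u_{0,j}[b]$ was designed for the exterior field $b$, whereas the drop that starts from it generates an exterior field of its own. We show that the two can be made to agree.

\begin{proposition}\label{fixed}
For all $\kappa\geq1$ and $j\geq1$, there is a $b\in\fB$ such that the solution of \eqref{fb} with datum $u_{0,j}[b]$ is smooth on $[0,T]$ and has vorticity $\om_j[b]$.
\end{proposition}

\begin{proof}
Let $\Lambda_j=1+\sup_{b,t}\|\om_j[b](t)\|_{H^3}$, which is finite because $\fB$ is compact. Given $b\in\fB$, let $(u,\Om(t))$ be the maximal smooth solution with datum $u_{0,j}[b]$. Let $\om$ be its vorticity, and put
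\[
\Lambda(t)=\max_{s\leq t}\ \max\Big\{\frac2\ve\|\om(s)\|_{L^4},\ \frac1{\Lambda_j}\|\om(s)\|_{H^3}\Big\}.
\]
Then $\Lambda(0)<1$. While $\Lambda\leq2$ and $t\leq T$, proposition \ref{outer} and corollary \ref{cont} apply. The solution therefore exists up to the time $t^\sharp$, defined as the first time at which $\Lambda=2$, or as $T$ if there is no such time in $[0,T]$. On $[0,t^\sharp]$ it is bounded in every $C^m$, uniformly in $b$.

Let $\theta=\min\{1,2-\Lambda\}$ on $[0,t^\sharp]$, and $\theta=0$ afterwards. The field $e=u-K\om$ belongs to $\mathcal V$. Define
\[
\mathcal T(b)(t)=\Ext\Big(e(0)+\int_0^t\theta\,\partial_te\,ds\Big).
\]
By \eqref{o3}, $\mathcal T$ maps $\fB$ into itself.

We check that $\mathcal T$ is continuous. If $b_n\to b$, the data converge in $C^\infty$. By the uniform bounds, along a subsequence, $t_n^\sharp$ converges to some $t_\infty$ and the solutions converge in $C^\infty$ to a smooth solution on $[0,t_\infty]$. By uniqueness, this is the solution associated with $b$. Moreover $\Lambda_n\to\Lambda$ on $[0,t_\infty)$, and either $t_\infty=T$ or $\Lambda(t_\infty)=2$. It follows that $\theta_n\partial_te_n\to\theta\,\partial_te$ in $\mathcal V$, boundedly and for almost every $t$. Thus $\mathcal T(b_n)\to\mathcal T(b)$.

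By Schauder's theorem, $\mathcal T$ has a fixed point $b$. Let $[0,t_*]$ be the largest subinterval of $[0,T]$ on which $\Lambda\leq1$. There $\theta=1$, so $b=e$ in $B_{1/2}$. As $\om$ is supported in $B_{1/4}$, equation \eqref{vort} is then the same as \eqref{model}. Smooth solutions of \eqref{model} are determined by their initial values, so $\om=\om_j[b]$ on $[0,t_*]$. By theorem \ref{core}(a) and the definition of $\Lambda_j$, this implies $\Lambda(t_*)<1$. Hence $t_*=T$.
\end{proof}

\subsection{Convergence}\label{convergence}
Fix $\kappa\geq1$, and let $(u_j,\rho_j)$ be the solution given by proposition \ref{fixed}. By theorem \ref{core}(a), it obeys \eqref{o1}--\eqref{o3} on all of $[0,T]$. By theorem \ref{core}(b), it is bounded in every $C^m$ on each interval $[0,t_i]$, uniformly in $j$. The equations give the same bounds for its time derivatives.

A diagonal argument now produces a subsequence that converges, on compact subintervals of $[0,T)$, to a smooth solution $(u,\rho)$ of \eqref{fb} with datum $u_{0\kappa}\in\cK$. By theorem \ref{core}(d), we may also assume that $X_j(t,0)$ converges uniformly on $[0,T]$ to a curve $x(t)$. This curve is a particle trajectory of $u$. Put $x_*=x(T)$.

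Theorem \ref{core}(c) passes to the limit and gives
\begin{equation}\label{blow}
|\om(t_i,x(t_i))|\geq h_i/2\quad\text{for all }i,
\end{equation}
which proves part 1. Estimates \eqref{o1} and \eqref{o2} also pass to the limit. They give the bounds on $\rho$ and the $W^{1,4}$ bound on $u$. They also bound $\partial_t\rho$ in every $C^m$, so $\rho(t)$ converges as $t\to T$. This proves part 2.

Finally, by theorem \ref{core}(d), all derivatives of $\om$ are bounded outside $B_r(x_*)$ for $t$ near $T$. In $B_{3/4}$ we have $u=K\om+e$, with $\om$ bounded in $L^4$ and $e$ harmonic and bounded in $L^2$. Interior elliptic regularity, together with \eqref{o1} in $\Sigma(t)$, gives part 3. \qed

\subsection{Proof of corollary \ref{limit}}
The spatial bounds in section \ref{convergence}, and the resulting bounds on $\partial_t\om$, are uniform in $\kappa$. Along a sequence $\kappa\to\infty$, the vorticities therefore converge in $C^0([0,t_i],C^m)$ for all $i$ and $m$. By \eqref{o1} and \eqref{o2}, $\rho\to0$ in $C^\infty$ and $Qu\to0$ in $L^2$. So the velocities converge to the divergence free field on $\Om$ that is tangent to $\partial\Om$ and has the limiting vorticity. This field satisfies \eqref{vort}. Since $\Om$ is simply connected, it solves the Euler equations in the fixed ball. The lower bounds \eqref{blow} persist in the limit, so its lifespan is $T$. \qed

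\end{document}
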